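\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sn}[1]{\|#1\|_{\vartheta}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\wPi}{\widetilde{\Pi}}

\title{Posterior Concentration Versus Mixing Under Sparsity:\\ A Barrier Common to All Priors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Continuous shrinkage priors are meant to match the accuracy of two-groups priors while giving a posterior that is easier to explore. We determine how much any prior can gain in this way. The mean is a rank-one array of order $r\ge2$ and side $n$, whose factors have at most $q$ non-zero entries, and it is observed in Gaussian noise. This covers biclustering, sparse PCA and tensor PCA. A squared contraction rate of order $q\log n$ is attainable, while efficient algorithms are conjectured to stop at $\Gamma=\min(q^r,n^{r/2})$. We prove that \emph{every} prior whose maximal posterior risk $R$ is below $\Gamma$ by a fixed power of $\log n$ has a posterior with a bottleneck. For typical signals, its Poincar\'e constant is at least $\exp\{c(\Gamma/(R\log^2n))^{1/(2r)}\}$. The same bound holds for the mixing time of a large class of samplers, which includes Metropolis--Hastings chains with arbitrary data-free proposals in arbitrary parametrizations. No complexity assumption is used, and the prior may be dependent, hierarchical, improper or itself intractable.

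In the second part we show that the threshold is sharp up to logarithms when $r$ is even or $q\le\sqrt n$. When $q\le\sqrt n$, horseshoe-type priors attain it. For nearly black vectors we show that every posterior with minimax risk has relaxation time at least $n/q$ up to logarithms, and that horseshoe-type priors match this bound as well.
\end{abstract}

\noindent\emph{Keywords:} posterior concentration, horseshoe, one-group prior, Poincar\'e inequality, Markov chain Monte Carlo, sparse PCA, tensor PCA.

\section{Introduction}

The classical Bayesian description of sparsity is a two-groups prior, under which each effect is either zero or drawn from a slab. Such priors have excellent frequentist properties \citep{CV2012}, but their posteriors live on exponentially many models. One-group priors, such as the horseshoe \citep{CPS2010} and the Dirichlet--Laplace prior \citep{BPPD2015}, replace the discrete choice by a continuous one. They rest on two hopes: that little accuracy is lost, and that the posterior becomes easier for Markov chain Monte Carlo.

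The first hope is well understood in the normal means model. \citet{PKV2014} obtained the minimax rate for the horseshoe. \citet{GC2015} extended this to a class of horseshoe-type priors, obtained the exact minimax constant, and proved that the induced tests are asymptotically Bayes optimal. Later work treats unknown sparsity \citep{PSV2017}, sharp contraction \citep{Song2020} and false discovery rates \citep{BCV2026}. Much less is known about the second hope. \citet{YWJ2016} showed by example that a well concentrated posterior can mix slowly. Such an example leaves open whether a better prior would have avoided the problem.

This article asks whether a suitable prior can always combine the accuracy of the two-groups answer with fast mixing. The question matters most where the two-groups computation is believed to be hard. The standard examples are those in which the non-zero means form a block of a matrix or tensor. For an array of order $r$ and side $n$, with a block of side $q$, the statistical rate is about $q$. Known efficient methods need a squared signal norm of about $\Gamma=\min(q^r,n^{r/2})$. Reductions from planted clique and low-degree calculations, for this model and close variants, suggest that $\Gamma$ cannot be improved \citep{MW2015,CdO2021,TWZ2026,FS2026}.

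Lower bounds for Markov chains in such problems go back to \citet{Jerrum1992}. Bottlenecks were found for tensor PCA by \citet{BGJ2020}, and for sparse PCA and sparse tensor PCA by \citet{BWZ2023} and \citet{CSZ2024}. The closest general result is that of \citet{BEHSWZ2022}, who deduce slow mixing from low-degree hardness in Gaussian additive models with a transitive symmetry. In all these works the chain targets a Gibbs measure built on a specified set of candidate signals. The temperature, and sometimes the sparsity level, may vary, but the form of the prior is fixed. They therefore do not address the proposal behind one-group priors, which is to change the prior. That proposal cannot be dismissed in advance. \citet{GJX2023} showed that enlarging the state space rescues local dynamics for planted clique, and \citet{DS2026} reach the threshold for tensor PCA with annealed and averaged local chains.

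Our main result is that no change of prior goes beyond $\Gamma$. We assume nothing about the prior except that its posterior is accurate. If the posterior risk is below $\Gamma$ by a power of $\log n$, then the parameter space splits into a group of values that ignore the signal and a group that detects it. The region between them has superpolynomially small posterior mass relative to the first group. Thus a two-groups structure reappears in every sufficiently accurate posterior. The statement does not follow from the planted clique conjecture, because evaluating the prior, or drawing a proposal, may itself be an intractable computation.

We also prove a converse. When $r$ is even or $q\le\sqrt n$, an explicit prior attains the rate $\Gamma$, up to a logarithm, with polynomial relaxation time. In these cases the conjectured computational threshold is exactly, up to logarithms, the best contraction rate among posteriors with polynomial relaxation time. For $q\le\sqrt n$ the horseshoe-type priors of \citet{GC2015} attain it, although they ignore the block structure entirely.

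We borrow from \citet{BGJ2020} and \citet{BEHSWZ2022} the idea of comparing the posterior with the posterior given pure noise. The difficulty is that an arbitrary prior can put mass on arrays that are very large, or very concentrated on a few rows or entries, and these might bridge the two groups. The new step, Lemma \ref{L:tail}, shows that such bridges are incompatible with accuracy. If a bridge had appreciable mass, a nearly undetectable amount of extra noise would make it dominate the posterior.

Section 2 describes the model, the priors and the samplers. Section 3 contains the lower bounds. Section 4 treats nearly black vectors and the sharpness of the threshold. Section 5 discusses limitations and open problems. The proofs are in the Appendix.

\subsection*{Notations and Definition}
Arrays are identified with vectors in $\R^N$. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the Euclidean inner product and norm, and $\|\cdot\|_{\op}$ for the operator norm of a matrix. The set of vectors in $\R^n$ with at most $q$ non-zero entries is $\ell_0[q]$. We write $A_n\lesssim B_n$ if $A_n\le CB_n$ for all large $n$, with $C$ free of $n$. The symbol $Z$ always denotes a standard normal vector in $\R^N$.

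\begin{definition}
The \emph{Poincar\'e constant} $C_P(\mu)$ of a probability measure $\mu$ on $\R^N$ is the smallest $C\in[0,\infty]$ such that $\Var_\mu f\le C\int\|\nabla f\|^2d\mu$ for all bounded $f$ with bounded continuous gradient.
\end{definition}

When $\mu$ has a smooth positive density, $C_P(\mu)$ is the relaxation time of the Langevin diffusion that targets $\mu$.

\section{Sparse Normal Means, General Priors and Samplers}

We observe
\begin{equation}\label{model}
X=\theta_0+Z\in\R^N .
\end{equation}
Except in Section 4.1, $N=n^r$ for a fixed $r\ge2$, and $\theta_0$ belongs to
\[
\Theta_r[q]=\{u_1\otimes\dots\otimes u_r:\ u_l\in\ell_0[q]\text{ for all }l,\ \|u_1\otimes\dots\otimes u_r\|\le n^r\},\qquad 1\le q\le n .
\]
For $r=2$ this is the biclustering, or asymmetric sparse PCA, model. For $q=n$ it is tensor PCA. Throughout,
\[
\Gamma=\min(q^r,n^{r/2}).
\]

A \emph{prior} is any non-zero Borel measure $\Pi$ on $\R^N$ such that $\int e^{-\|x-\theta\|^2/2}\Pi(d\theta)<\infty$ for all $x$. It may depend on $n$ and $q$, and it need not be supported on $\Theta_r[q]$. The posterior given $X=x$ is denoted by $\Pi_x$. Posteriors at different data are related by
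\begin{equation}\label{tilt}
\Pi_{x+w}(d\theta)\ \propto\ e^{\ip{\theta}{w}}\,\Pi_x(d\theta).
\end{equation}
We measure accuracy by the maximal \emph{posterior risk}
\begin{equation}\label{risk}
R(\Pi)=\sup_{\theta_0}E_{\theta_0}\int\|\theta-\theta_0\|^2\,\Pi_X(d\theta),
\end{equation}
the supremum being over the parameter set. The expectation in \eqref{risk} is the mean square error of the posterior mean plus the expected total posterior variance. These are the two quantities through which \citet{PKV2014} and \citet{GC2015} prove contraction.

\begin{prop}\label{P:minimax}
Every prior has $R(\Pi)\ge c_0q$ on $\Theta_r[q]$, where $c_0>0$ is a numerical constant. Some prior supported on finitely many sparse rank-one arrays has $R(\Pi)\lesssim q\log n$.
\end{prop}
\begin{proof}See Appendix.\end{proof}

Samplers often work with latent variables, such as local and global scales, factors or indicators. A \emph{parametrization} of $\Pi$ consists of a standard Borel space $\Omega$, a measurable map $\Phi:\Omega\to\R^N$, and a measure $\wPi$ on $\Omega$ whose image under $\Phi$ is $\Pi$. The posterior on $\Omega$ is
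\[
\wPi_x(d\omega)\propto e^{-\|x-\Phi(\omega)\|^2/2}\,\wPi(d\omega).
\]
Some restriction on the sampler is needed, since an exact posterior draw is a Markov kernel too.

\begin{definition}\label{D:sampler}
Let $Q$ be a Markov kernel from $\Omega$ to $(\R^N)^L$ that does not depend on the data. A Markov kernel $P$ on $\Omega$ is \emph{guided by $Q$} if, for every $\omega$, one can couple $(c_1,\dots,c_L)\sim Q(\omega,\cdot)$ and $\omega'\sim P(\omega,\cdot)$ so that
\[
\min_{l\le L}\|\Phi(\omega')-c_l\|\le n^{-r/4}.
\]
\end{definition}

In words, a list of $L$ candidates is drawn without looking at the data. The data may then be used in any way to choose a candidate and to move it slightly. The candidates may be arbitrarily far from the current state, and $P$ need not be reversible. The definition covers the following samplers, and mixtures of them.
\begin{enumerate}[(a)]
\item Metropolis--Hastings with any data-free proposal on $\Omega$. Here $L=2$: the current point and the proposal. Examples are random walks with any step size, birth, death and swap moves, and Crank--Nicolson proposals.
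\item Gibbs or locally informed updates that choose among at most $L$ neighbouring states.
\item The Metropolis-adjusted Langevin algorithm in $\theta$, when the prior is smooth and the step size $h$ satisfies $h\|X\|\le n^{-r/4}$. The data enter its proposal only through the term $hX$.
\end{enumerate}

\section{A Barrier Common to All Accurate Posteriors}

Theorem \ref{T:main} describes the shape of an accurate posterior, and Theorem \ref{T:chain} gives the consequence for samplers. Both concern a typical sparse signal. Let $\xi_1,\dots,\xi_r$ be independent and uniform on the vectors in $\{-1,0,1\}^n$ with exactly $q$ non-zero entries. For $\lambda>0$ put
\begin{equation}\label{signal}
\vartheta=\lambda q^{-r/2}\,\xi_1\otimes\dots\otimes\xi_r,\qquad\text{so that }\|\vartheta\|=\lambda .
\end{equation}
We take $\vartheta$ independent of $Z$, and $X=\vartheta+Z$.

\begin{thm}\label{T:main}
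For each $r\ge2$ there are constants $c,C>0$, depending only on $r$, with the following property. Let $n\ge C$ and $1\le q\le n$, and let $\Pi$ be any prior whose posterior risk on $\Theta_r[q]$ satisfies
\[
R=R(\Pi)\le\frac{\Gamma}{C(\log n)^{2r+2}} .
\]
Put
\begin{equation}\label{defm}
\lambda^2=R\log n,\qquad m=\Big\lfloor c\Big(\frac{\Gamma}{R\log^2n}\Big)^{1/(2r)}\Big\rfloor,\qquad S(\theta)=\ip{\theta}{\vartheta}.
\end{equation}
Then, with probability at least $1-C/\log n$ over $(\vartheta,Z)$, the following hold.
\begin{enumerate}[(i)]
\item $\Pi_Z(|S|\le m/10)\ge1-e^{-m}$ and $\Pi_X(\|\theta-\vartheta\|\le\lambda/2)\ge1/2$. The latter ball lies in $\{S\ge m/3\}$.
\item For every $u\in[0,1]$,
\[
\Pi_{Z+u\vartheta}(m/10<S<m/3)\le e^{-m/2}\,\Pi_{Z+u\vartheta}(S\le m/10).
\]
\item $C_P(\Pi_X)\ge e^{m/3}$.
\end{enumerate}
\end{thm}
\begin{proof}See Appendix.\end{proof}

Parts (i) and (ii) say that the posterior has two groups. As the signal is switched on, at least half of the mass moves from $\{S\le m/10\}$ to $\{S\ge m/3\}$, while the region in between stays almost empty. By continuity there is a value of $u$ at which each group carries about half of the posterior.

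As an example, take $r=2$ and $q=\lfloor\sqrt n\rfloor$. By Proposition \ref{P:minimax}, the posterior risk can be of order $\sqrt n\log n$. Yet every prior with posterior risk at most $n^{1-\epsilon}$ has relaxation time at least $\exp(n^{\epsilon/4-o(1)})$.

The Poincar\'e constant refers to the coordinates $\theta$, and one might hope to escape it by reparametrizing or by making large jumps. The next theorem rules this out for the samplers of Definition \ref{D:sampler}.

\begin{thm}\label{T:chain}
Consider the set-up of Theorem \ref{T:main}. Fix any parametrization of $\Pi$ and any kernel $Q$ as in Definition \ref{D:sampler}, with $L\le e^{m/2}$. With probability at least $1-C/\log n$ over $(\vartheta,Z)$, the following holds simultaneously for all kernels $P$ that are guided by $Q$ and leave $\wPi_X$ invariant. If $(\omega_k)$ is the chain with kernel $P$ and $\omega_0\sim\wPi_Z$, then
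\[
\Pr\big(\|\Phi(\omega_k)-\vartheta\|\ge\lambda-1\text{ for all }k\le e^{m/2}\big)\ge1-e^{-m/4},
\]
where the probability is over the chain. Moreover, the law of $\omega_k$ is at total variation distance more than $1/4$ from $\wPi_X$ for all $k\le e^{m/2}$.
\end{thm}
\begin{proof}See Appendix.\end{proof}

The initial law $\wPi_Z$ is the posterior that the noise alone would have produced, so it is independent of the signal. For $e^{m/2}$ steps the chain does essentially no better than the estimate zero, whose error is $\lambda$. In particular, its mixing time from the worst initial state exceeds $e^{m/2}$.

\begin{remark}\label{R:weak}
The proofs use accuracy in only two places. The first is $E\int\|\theta\|^2d\Pi_Z\le\lambda^2$, which says that pure noise is not mistaken for a signal larger than $\vartheta$. This is automatic for priors supported in the ball of radius $\lambda$, including the law of $\vartheta$. It can be replaced by the contraction statement $E\,\Pi_Z(\|\theta\|>\lambda)\le n^{-r-1}$; see the proof of Lemma \ref{L:norm}. The second is that $\Pi_X(\|\theta-\vartheta\|\le\lambda/2)\ge1/2$ with high probability. The results therefore also apply to priors that are designed for the particular signal law \eqref{signal}.
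\end{remark}

\section{Sharpness and the Near Optimality of Horseshoe-type Priors}

We now turn to what can be achieved. Following \citet{GC2015}, a \emph{horseshoe-type prior} with global parameter $\tau\in(0,1)$ has independent coordinates $\theta_i\mid v_i\sim N(0,\tau^2v_i)$. The local variances $v_i$ have density $v^{-3/2}\ell(v)$, where $\ell$ is positive and bounded and has a positive limit at infinity. The horseshoe, Strawderman--Berger and Cauchy priors are examples.

We use one result from that paper. Its Theorems 3.1 and 3.2 together show that, on the vectors in $\R^N$ with at most $s$ non-zero entries,
\begin{equation}\label{GC}
R(\Pi)\lesssim s\log(1/\tau)+N\tau\sqrt{\log(1/\tau)},\qquad\text{if }\tau\to0,\ s\to\infty\text{ and }s=o(N).
\end{equation}

\subsection{Nearly Black Vectors}
In this subsection $N=n$ and the parameter set is $\ell_0[q]$. There is no computational gap here, but accuracy still forces a bottleneck of polynomial size.

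\begin{thm}\label{T:black}
There is a numerical constant $c>0$ such that the following holds. Let $1\le q\le n/2$ and $q\le R\le\sqrt{nq/512}$. For every prior on $\R^n$ with $R(\Pi)\le R$ on $\ell_0[q]$, there is $\theta_0\in\ell_0[q]$ such that
\[
P_{\theta_0}\Big(C_P(\Pi_X)\ge c\,\frac{nq^2}{R^3}\Big)\ge\frac12 .
\]
\end{thm}
\begin{proof}See Appendix.\end{proof}

\begin{thm}\label{T:horse}
For a horseshoe-type prior, $C_P(\Pi_x)\le C/\tau$ in every dimension and for all data $x$. The constant $C$ depends only on $\ell$.
\end{thm}
\begin{proof}See Appendix.\end{proof}

Let $q\to\infty$ and $q=o(n)$. The minimax rate is then $q\log(n/q)$ \citep{DJHS1992}. By Theorem \ref{T:black}, every prior attaining this rate has worst-case relaxation time at least of order $(n/q)\log^{-3}(n/q)$. \citet{GC2015} recommend $\tau=(q/n)\sqrt{\log(n/q)}$. By \eqref{GC} and Theorem \ref{T:horse}, this choice attains the minimax rate with relaxation time of order at most $(n/q)\log^{-1/2}(n/q)$. Among all priors with minimax posterior risk, horseshoe-type priors thus have the smallest relaxation time, up to a factor $\log^{5/2}(n/q)$.

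\subsection{The Best Rate Under Polynomial Relaxation Time}
We return to $\Theta_r[q]$. When $q>\sqrt n$, a prior with independent entries has too many non-zero means to estimate. For even $r$ we use instead the unfolding of \citet{RM2014}. Put $d=n^{r/2}$ and arrange each array as a $d\times d$ matrix, with the first $r/2$ indices labelling the rows. Every element of $\Theta_r[q]$ then has rank at most one. The \emph{unfolded prior} is the image under $(u,g)\mapsto ug^{\top}$ of the product of the uniform law on the unit sphere of $\R^d$ and Lebesgue measure on $\R^d$.

\begin{thm}\label{T:unfold}
Let $r$ be even and $d\ge3$. The unfolded prior satisfies $R(\Pi)\le Cd$ on $\Theta_r[q]$, and $C_P(\Pi_x)\le C(d+\|x\|_{\op}^2)^4$ for all $x$. Here $C$ is a numerical constant.
\end{thm}
\begin{proof}See Appendix.\end{proof}

Say that a sequence of priors has \emph{polynomial relaxation time} if there is $A<\infty$ such that, for all large $n$ and all $\theta_0\in\Theta_r[q]$, we have $C_P(\Pi_X)\le n^A$ with $P_{\theta_0}$-probability at least $1/2$.

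\begin{thm}\label{T:threshold}
Fix $r\ge2$ and let $q=q_n\to\infty$.
\begin{enumerate}[(i)]
\item Every sequence of priors with polynomial relaxation time has $R(\Pi)\gtrsim\Gamma/(\log n)^{2r+2}$.
\item If $r$ is even or $q\le\sqrt n$, some sequence of priors with polynomial relaxation time has $R(\Pi)\lesssim\Gamma\log n$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) There is nothing to prove unless the hypothesis of Theorem \ref{T:main} holds. If it does, averaging over $\vartheta$ gives a fixed $\theta_0\in\Theta_r[q]$ for which $C_P(\Pi_X)\ge e^{m/3}$ with probability more than $1/2$. Hence $m\le3A\log n$, and \eqref{defm} gives the claim.

(ii) If $q\le\sqrt n$, use a horseshoe-type prior on the $N$ entries, with $\tau=1/N$. Apply \eqref{GC} with $s=q^r=\Gamma$, and Theorem \ref{T:horse}. If $q>\sqrt n$ and $r$ is even, then $\Gamma=d$. Apply Theorem \ref{T:unfold}, noting that $\|X\|_{\op}\le n^r+\sqrt{10d}$ with probability at least $1/2$, by fact (F4) of the Appendix.
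\end{proof}

For matrices, Theorem \ref{T:threshold} settles all growing sparsity levels: the best rate is $\min(q^2,n)$ up to logarithms.

\section{Discussion}
We have shown that accuracy alone determines whether a posterior must have a superpolynomial bottleneck. Horseshoe-type priors do about as well as any prior can, both for nearly black vectors and for sparse blocks with $q\le\sqrt n$. For such blocks, a prior that exploits the structure to gain more than a power of $\log n$ must give up polynomial relaxation time, whatever continuous relaxation or hierarchy it uses.

The results have four limitations. First, Theorem \ref{T:chain} uses one particular uninformative initial law, which is not available to the statistician. It bounds the mixing time, but it does not exclude success from a specially designed starting point. Many earlier bottleneck bounds share this feature; see \citet{BMNW2023} for a discussion. Second, Definition \ref{D:sampler} does not cover exact updates of large blocks of parameters. Third, the theorems concern posterior concentration. They make no claim about a diffuse posterior whose mean or mode happens to be accurate, nor about likelihoods raised to a large power. Fourth, we do not expect the exponent $1/(2r)$ in \eqref{defm} to be optimal. For specific Gibbs measures, \citet{BWZ2023} and \citet{BEHSWZ2022} obtain larger barriers.

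Finding the best exponent valid for all priors is an open problem. So is part (ii) of Theorem \ref{T:threshold} for odd $r$ and $q>\sqrt n$.

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{lem}{0}
\section*{Appendix}

We use the following standard facts.
\begin{enumerate}[(F1)]
\item If $f$ is a multilinear polynomial of degree $r$ in independent uniform signs, then $Ef^{2m}\le(2m-1)^{rm}(Ef^2)^m$ \citep[Theorem 9.21]{OD2014}.
\item A density proportional to $e^{-V}$ with $\nabla^2V\ge\kappa I$ has $C_P\le1/\kappa$. The Poincar\'e constant of a product is the maximum of those of its factors. Multiplying a density by a function $w$ and renormalizing multiplies $C_P$ by at most $\sup w/\inf w$ \citep[Chapter 4]{BGL2014}.
\item A log-concave probability measure supported in a ball of radius $2$ has $C_P$ bounded by a numerical constant \citep{Bobkov1999}.
\item A $d\times d$ standard Gaussian matrix has $E\|Z\|_{\op}^2\le4d+1$. This follows from $E\|Z\|_{\op}\le2\sqrt d$ \citep{DS2001} and the Gaussian Poincar\'e inequality.
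\end{enumerate}

\begin{lem}\label{L:test}
Let $\mu$ be a probability measure on $\R^N$, let $S(\theta)=\ip{\theta}{w}$ with $w\ne0$, and let $a<b$ be such that $\mu(S\le a)\mu(S\ge b)>0$. Then
\[
C_P(\mu)\ge\frac{(b-a)^2\,\mu(S\le a)\,\mu(S\ge b)}{4\|w\|^2\,\mu(a<S<b)} .
\]
\end{lem}
\begin{proof}
Take $f=\psi(S)$, where $\psi$ is $C^1$, equals $1$ on $(-\infty,a]$ and $0$ on $[b,\infty)$, and has $|\psi'|\le2/(b-a)$. Then $\Var_\mu f\ge\mu(S\le a)\mu(S\ge b)$, and $\nabla f$ vanishes outside $\{a<S<b\}$.
\end{proof}

The next lemma is the key step. It turns weak control of an arbitrary posterior into exponential control. For a set $B$ of coordinates, $\theta_B$ denotes the restriction of $\theta$ to $B$.

\begin{lem}\label{L:tail}
Let $\Pi$ be any prior, $B$ a non-empty set of coordinates, $t\ge2$ and $\rho^2\ge2t\sqrt{|B|}$. Put $\beta=E\,\Pi_Z(\|\theta_B\|>\rho)$. With probability at least $1-200(\beta+e^{-t})$,
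\begin{equation}\label{tame}
\Pi_Z(\|\theta_B\|>y\rho)\le700\,e^{-y}\qquad\text{for all }y\ge1 .
\end{equation}
\end{lem}
\begin{proof}
Let $W$ be independent of $Z$, with independent standard normal entries on $B$ and zeros elsewhere. Put $\mathcal A=\{z:\Pi_z(\|\theta_B\|>\rho)\ge1/2\}$, so that $P(Z\in\mathcal A)\le2\beta$.

Fix $z$ at which \eqref{tame} fails for some $y\ge1$, and let $H=\{\|\theta_B\|>y\rho\}$. For each $\theta$ we have $P(\ip{\theta}{W}\ge\|\theta_B\|)>1/7$. Hence the $\Pi_z$-fraction of $H$ on which $\ip{\theta}{W}\ge\|\theta_B\|$ has mean more than $1/7$. This fraction lies in $[0,1]$, so it is at least $1/14$ with probability at least $1/14$. On that event,
\[
\int_He^{\ip{\theta}{W}/\rho}\,d\Pi_z\ge e^y\,\Pi_z(H)/14>50 .
\]
On the other hand, $\int_{\{\|\theta_B\|\le\rho\}}e^{\ip{\theta}{W}/\rho}d\Pi_z$ has mean at most $e^{1/2}$. So it exceeds $47$ with probability at most $1/28$. By \eqref{tilt}, it follows that $z+W/\rho\in\mathcal A$ with probability at least $1/28$. Therefore
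\begin{equation}\label{push}
P(\text{\eqref{tame} fails})\le28\,P(Z+W/\rho\in\mathcal A).
\end{equation}

Let $s=\rho^{-2}$, and let $\Lambda$ be the density of the law of $Z+W/\rho$ with respect to the law of $Z$. Note that $ts\le1/2$. Use $\log(1+s)\ge s-s^2/2$, and $-\log(1-x)\le x+x^2$ for $0\le x\le1/2$, to get
\[
E\Lambda(Z)^t=\big[(1+s)^{(1-t)/2}(1-(t-1)s)^{-1/2}\big]^{|B|}\le e^{|B|t^2s^2}\le e^{1/4}.
\]
By H\"older's inequality, and since $x^{1-1/t}\le e(x+e^{-t})$ for $x\ge0$,
\[
P(Z+W/\rho\in\mathcal A)\le e^{1/4}P(Z\in\mathcal A)^{1-1/t}\le e^{5/4}(2\beta+e^{-t}).
\]
Combining this with \eqref{push} proves the lemma, as $56e^{5/4}<200$.
\end{proof}

\paragraph{Notation for the proofs of Theorems \ref{T:main} and \ref{T:chain}.}
Put
\[
p=q/n,\qquad a=\lambda q^{-r/2},\qquad t=(r+1)\log n,\qquad\Delta=\Gamma/\lambda^2,\qquad K=(n+1)^r .
\]
In \eqref{defm} take $c=\frac12(6000(r+1))^{-1/(2r)}$, so that
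\begin{equation}\label{mchoice}
(2m)^{2r}\cdot\frac{2t}{\Delta}\le\frac1{3000}.
\end{equation}
Taking $C$ large makes $m/\log n$ as large as we wish, and makes $\Delta\ge\log n$. We may therefore assume that $n$, $K$, $\lambda^2$ and each numerical constant below are at most $e^{m/100}$. Since $\lambda^2\le\Gamma$, we have $\vartheta\in\Theta_r[q]$ and $n^{-r/4}\le1/\lambda$. Proposition \ref{P:minimax} gives $\lambda^2\ge q$ for large $n$. Hence
\begin{equation}\label{mlambda}
m\le\Delta^{1/(2r)}\le\sqrt q\le\lambda .
\end{equation}

For $J\subset\{1,\dots,r\}$, a \emph{slice of type $J$} is a set of entries $e=(e_1,\dots,e_r)$ obtained by fixing the indices $e_l$ for $l\in J$. If $|J|=j$, there are $n^j$ such slices. Each has $n^{r-j}$ entries, and together they partition the array. There are $K$ slices in all, from the whole array down to the single entries. To a slice $B$ with $|J|=j$ attach the radius $\rho_B=\rho_j$, where
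\[
\rho_j^2=\frac{2t\,q^jn^{r-j}}{\Gamma}.
\]
The number $q^jn^{(r-j)/2}$ is a weighted geometric mean of $q^r$ and $n^{r/2}$, so it is at least $\Gamma$. Also $\Gamma^2\le n^r$. Consequently,
\begin{equation}\label{radii}
\rho_j^2\ge2t\sqrt{n^{r-j}},\qquad\frac{p^j\lambda^2}{\rho_j^2}\le\frac1\Delta,\qquad a^2p^{r-j}\rho_j^2=\frac{2t}{\Delta}.
\end{equation}
Call a slice \emph{active} if it meets the support of $\vartheta$. This has probability $p^j$. Define the random norm
\[
\sn{\theta}=\max_{B\text{ active}}\|\theta_B\|/\rho_B ,
\]
and note that $\sn{\theta}\le\|\theta\|$. Finally, define the random cone
\[
\mathcal N=\{\theta:\ |S(\theta)|\le\sn{\theta}/20\}.
\]

\begin{lem}\label{L:norm}
With probability at least $1-200\cdot2^r(\Delta^{-1}+n^{-1})$,
\begin{equation}\label{normtail}
\Pi_Z(\sn{\theta}>y)\le700\,Ke^{-y}\qquad\text{for all }y\ge1 .
\end{equation}
\end{lem}
\begin{proof}
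By \eqref{radii}, Lemma \ref{L:tail} applies to each slice $B$ with $\rho=\rho_B$. Write $\beta_B$ for the corresponding $\beta$. Since $0\in\Theta_r[q]$, we have $E\int\|\theta\|^2d\Pi_Z\le\lambda^2$. The slices of one type are disjoint, so their $\beta_B$ sum to at most $\lambda^2/\rho_j^2$. (Under the alternative assumption in Remark \ref{R:weak}, the sum is at most $\lambda^2/\rho_j^2+n^{j-r-1}$, which only changes a constant.)

Whether a slice is active is independent of $Z$. Hence the expected number of active slices that violate \eqref{tame} is at most
\[
200\sum_{J}p^{|J|}\Big(\frac{\lambda^2}{\rho_{|J|}^2}+n^{|J|}e^{-t}\Big)\le200\cdot2^r\Big(\frac1\Delta+\frac1n\Big).
\]
If there is no such slice, \eqref{normtail} follows by a union bound.
\end{proof}

\begin{lem}\label{L:cone}
For every fixed $\theta\in\R^N$, we have $P(\theta\notin\mathcal N)\le Ke^{-2m}$.
\end{lem}
\begin{proof}
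The random number $\sn{\theta}$ takes one of the at most $K$ values $\|\theta_B\|/\rho_B$. Fix such a value $y$. Obtain $\theta'$ from $\theta$ by setting to zero every entry that lies in some slice with $\|\theta_B\|>y\rho_B$. Then $\theta'$ is non-random, and $\|\theta'_B\|\le y\rho_B$ for all slices $B$. An entry in the support of $\vartheta$ lies only in active slices. So on the event $\sn{\theta}=y$ we have $S(\theta)=S(\theta')$. It is therefore enough to prove
\begin{equation}\label{goal}
P(|S(\theta')|>y/20)\le e^{-2m}.
\end{equation}
This is trivial if $y=0$, so let $y>0$.

Put $w_e=(\theta'_e)^2$, and let $b_e$ be the indicator that $\vartheta_e\ne0$. Given the supports of $\xi_1,\dots,\xi_r$, the variable $S(\theta')$ is a multilinear form of degree $r$ in independent signs. By (F1),
\[
E\,S(\theta')^{2m}\le(2m)^{rm}a^{2m}\,E\Big(\sum_ew_eb_e\Big)^m .
\]
We bound the last moment by a counting argument in the spirit of \citet{KV2000}. For entries $e^1,\dots,e^m$, let $J_k$ be the set of $l$ such that $e^k_l\in\{e^1_l,\dots,e^{k-1}_l\}$. A uniform $q$-subset of $\{1,\dots,n\}$ contains $i$ given points with probability at most $p^i$. Hence
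\[
E\,b_{e^1}\cdots b_{e^m}\le\prod_{k=1}^mp^{r-|J_k|}.
\]
Fix $e^1,\dots,e^{k-1}$. The entries $e^k$ with $J_k=J$ lie in at most $m^{|J|}$ slices of type $J$. So, by \eqref{radii},
\[
\sum_{e^k}w_{e^k}\,p^{r-|J_k|}\le\sum_Jm^{|J|}p^{r-|J|}y^2\rho_{|J|}^2=(m+1)^r\,\frac{2ty^2}{a^2\Delta}.
\]
Sum over $e^m,e^{m-1},\dots,e^1$ in turn and use \eqref{mchoice}. This gives $E\,S(\theta')^{2m}\le(y^2/3000)^m$. Markov's inequality now gives \eqref{goal}, because $400/3000<e^{-2}$.
\end{proof}

\paragraph{Proof of Theorem \ref{T:main}}
\begin{proof}
The measure $\Pi_Z$ is independent of $\vartheta$. By Lemma \ref{L:cone} and Fubini's theorem, $E\,\Pi_Z(\mathcal N^c)\le Ke^{-2m}$. So $\Pi_Z(\mathcal N^c)\le e^{-3m/2}$, except with probability $Ke^{-m/2}\le1/n$. Next, $E\,\Pi_X(\|\theta-\vartheta\|>\lambda/2)\le4R/\lambda^2=4/\log n$. So $\Pi_X(\|\theta-\vartheta\|\le\lambda/2)\ge1/2$, except with probability $8/\log n$. Let $\mathcal E$ be the event that these two bounds and \eqref{normtail} hold. It has probability at least $1-C/\log n$, and we work on it from now on.

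Let $G=\mathcal N\cap\{\sn{\theta}\le2m\}$. Then
\begin{equation}\label{G}
|S|\le m/10\ \text{ on }G,\qquad\Pi_Z(G^c)\le e^{-3m/2}+700Ke^{-2m}\le e^{-m}.
\end{equation}
If $\|\theta-\vartheta\|\le\lambda/2$, then $S(\theta)\ge\lambda^2/2\ge m/3$ by \eqref{mlambda}. This proves (i).

By \eqref{tilt} and \eqref{G}, for $0\le u\le1$,
\[
\frac{\Pi_{Z+u\vartheta}(m/10<S<m/3)}{\Pi_{Z+u\vartheta}(S\le m/10)}\le\frac{e^{m/3}\,\Pi_Z(G^c)}{e^{-m/10}\,\Pi_Z(G)}\le2e^{-17m/30}\le e^{-m/2}.
\]
This proves (ii). Finally, apply Lemma \ref{L:test} with $w=\vartheta$ and the levels $m/10$ and $m/3$. By (i) and (ii), it gives $C_P(\Pi_X)\ge e^{m/2}/(2\lambda^2)\ge e^{m/3}$.
\end{proof}

\paragraph{Proof of Theorem \ref{T:chain}}
\begin{proof}
We regard subsets of $\R^N$ and functions on $\R^N$ as objects on $\Omega$, through $\Phi$. Let
\[
\pi(\omega)=Q\big(\omega,\{c_l\notin\mathcal N\text{ for some }l\le L\}\big).
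\]
Neither $Q$ nor $\wPi_Z$ depends on $\vartheta$. So Lemma \ref{L:cone} gives $E\int\pi\,d\wPi_Z\le LKe^{-2m}$. Except with probability $Ke^{-m/2}\le1/n$, we therefore have
\begin{equation}\label{escape}
\int\pi\,d\wPi_Z\le e^{-m}.
\end{equation}
We work on the intersection of this event with $\mathcal E$. This intersection does not depend on $P$.

Put $\mathcal N^+=\{|S|\le\sn{\theta}/20+2\}$. If $c\in\mathcal N$ and $\|\theta-c\|\le1/\lambda$, then $|S(\theta)-S(c)|\le1$ and $\sn{c}\le\sn{\theta}+1$. Hence $\theta\in\mathcal N^+$. Since $P$ is guided by $Q$, it follows that $P(\omega,(\mathcal N^+)^c)\le\pi(\omega)$. Split $\mathcal N^+$ into
\[
A=\mathcal N^+\cap\{\sn{\theta}\le2m\},\qquad V=\mathcal N^+\cap\{\sn{\theta}>2m\}.
\]
Then $G\subset A$, and $|S|\le m/10+2$ on $A$.

Let $\nu=e^{S}\,\wPi_Z$. By \eqref{tilt}, this finite measure is a multiple of $\wPi_X$, so $\nu P=\nu$. By \eqref{normtail},
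\[
\nu(V)\le\sum_{i\ge2m}e^{2+(i+1)/20}\cdot700Ke^{-i}\le e^{-m}.
\]
A step out of $A$ ends either in $V$ or outside $\mathcal N^+$. We bound the first case by invariance and the second by \eqref{escape}:
\begin{equation}\label{flow}
\int_AP(\omega,A^c)\,\nu(d\omega)\le\nu(V)+e^{m/10+2}\int\pi\,d\wPi_Z\le10\,e^{-9m/10}.
\end{equation}

The restriction of $\wPi_Z$ to $G$ is at most $e^{m/10}\nu$. By invariance, the measure $\Pr(\omega_0\in G,\ \omega_k\in\cdot\,)$ is at most $e^{m/10}\nu$ for every $k$. A union bound over the steps, with \eqref{G} and \eqref{flow}, gives
\[
\Pr\big(\omega_k\notin A\text{ for some }k\le e^{m/2}\big)\le e^{-m}+e^{m/2}\cdot e^{m/10}\cdot10e^{-9m/10}\le e^{-m/4}.
\]
On $A$ we have $S\le m\le\lambda$, and so $\|\theta-\vartheta\|\ge(\lambda^2-S)/\lambda\ge\lambda-1$. This proves the first assertion. The second follows because $\lambda-1>\lambda/2$ and $\Pi_X(\|\theta-\vartheta\|\le\lambda/2)\ge1/2$.
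\end{proof}

\paragraph{Proof of Proposition \ref{P:minimax}}
\begin{proof}
The set $\Theta_r[q]$ contains a copy of $\{-1,1\}^q$, placed in a single fibre. Under the uniform law on this set, the Bayes risk is $c_0q$, where $c_0>0$ is the Bayes risk for one sign. Since $R(\Pi)$ is at least the maximal risk of the posterior mean, the first claim follows.

For the second claim, write $\theta_0=s\,u_1\otimes\dots\otimes u_r$ with $0\le s\le n^r$ and sparse unit vectors $u_l$. Approximate $s$ to within $1/2$, and each $u_l$ by a sparse unit vector to within $1/(2rn^r)$. This gives a set $\mathcal T$ of $M$ sparse rank-one arrays, with $\log M\lesssim q\log n$, such that every $\theta_0$ is within distance $1$ of some $\theta_1\in\mathcal T$. Let $\Pi$ be uniform on $\mathcal T$, and put
\[
\varphi(\theta)=\ip{\theta-\theta_0}{Z}-\tfrac12\|\theta-\theta_0\|^2,\qquad U=\max_{\theta\in\mathcal T}\big\{\varphi(\theta)+\tfrac14\|\theta-\theta_0\|^2\big\}.
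\]
The posterior is proportional to $e^{\varphi}$ and has entropy at most $\log M$. So $\int\varphi\,d\Pi_X\ge\varphi(\theta_1)-\log M$. Also $Ee^{U/2}\le M$, whence $EU\le2\log M$. Thus
\[
\tfrac14E\int\|\theta-\theta_0\|^2d\Pi_X\le EU-E\varphi(\theta_1)+\log M\le3\log M+\tfrac12 .\qedhere
\]
\end{proof}

\paragraph{Proof of Theorem \ref{T:black}}
\begin{proof}
Let $\mu^2=32R/q$. Choose a $q$-subset $I$ of the coordinates uniformly at random, and choose $i$ uniformly in $I$. Let $\theta_0=\mu1_I$, $X=\theta_0+Z$ and $X'=X-\mu1_{\{i\}}$.

Given $I\setminus\{i\}$, the index $i$ is uniform on $n-q+1\ge n/2$ points and is independent of $X'$. At these points the mean of $X'$ vanishes. Hence $v=\int\theta_i^2\,d\Pi_{X'}$ has $Ev\le2R/n$. Similarly, $E\int(\theta_i-\mu)^2d\Pi_X\le R/q=\mu^2/32$. By Markov's inequality, with probability at least $1/2$ we have both
\[
v\le v_0:=8R/n\qquad\text{and}\qquad\Pi_X(|\theta_i-\mu|\le\mu/2)\ge1/2 .
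\]
On this event $\Pi_X(\mu\theta_i\ge2)\ge1/2$, because $\mu^2\ge32$. Moreover, $\Pi_{X'}(|\mu\theta_i|>1)\le\mu^2v_0=256R^2/(nq)\le1/2$. By \eqref{tilt},
\[
\frac{\Pi_X(\mu\theta_i\le1)}{\Pi_X(1<\mu\theta_i<2)}\ge\frac{e^{-1}/2}{e^2\mu^2v_0}.
\]
Lemma \ref{L:test} then gives $C_P(\Pi_X)\ge e^{-3}/(16\mu^4v_0)=c\,nq^2/R^3$. Averaging over $I$ yields a fixed $\theta_0$ with the stated property.
\end{proof}

\paragraph{Proof of Theorem \ref{T:horse}}
\begin{proof}
By (F2) it is enough to treat one coordinate. Its prior density is
\[
g(\theta)=\frac{\tau}{\sqrt{2\pi}}\int_0^\infty v^{-2}e^{-\theta^2/(2v)}\,\ell(v/\tau^2)\,dv .
\]
As $\ell$ is bounded, $g(\theta)\le C\tau/\theta^2$. Choose $v_0$ such that $\ell$ is bounded away from zero on $[v_0,\infty)$. Integrating over $v\ge v_0+\theta^2$ only, we get $g(\theta)\ge c\tau/(4+\theta^2)$. So the posterior density is proportional to $we^{-V}$, where
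\[
V(\theta)=\tfrac12(\theta-x)^2+\log(4+\theta^2),\qquad w(\theta)=(4+\theta^2)g(\theta)/\tau .
\]
Here $V''\ge1/2$. The weight satisfies $w\ge c$ everywhere, $w\le5C$ on $|\theta|\ge1$, and $\int_{-1}^1w\le5/\tau$.

Let $\theta_*$ minimize $V$. Given $f$, put $h=f-f(\theta_*)$ and $D=\int f'^2e^{-V}$. On each side of $\theta_*$, reflect $V$ evenly and $h$ oddly about $\theta_*$, and apply (F2). Adding the two bounds gives $\int h^2e^{-V}\le2D$. For $y$ between $\theta_*$ and $\theta$ we have $V(\theta)-V(y)\ge(\theta-y)^2/4$. So the Cauchy--Schwarz inequality gives
\[
h(\theta)^2e^{-V(\theta)}\le D\,\Big|\int_{\theta_*}^\theta e^{V(y)-V(\theta)}dy\Big|\le\sqrt\pi\,D .
\]
Therefore
\[
\int h^2we^{-V}\le\Big(10C+\frac{5\sqrt\pi}{\tau}\Big)D\le\frac{C'}{\tau}\int f'^2we^{-V}.
\]
The posterior variance of $f$ is at most the posterior mean of $h^2$, so the theorem follows.
\end{proof}

\paragraph{Proof of Theorem \ref{T:unfold}}
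\begin{proof}
Under the posterior, $u$ has density proportional to $\exp(\|X^{\top}u\|^2/2)$ on the sphere, and
\begin{equation}\label{rep}
\theta=uu^{\top}X+u\gamma^{\top},\qquad\text{with }\gamma\sim N(0,I_d)\text{ independent of }u .
\end{equation}
Let $\sigma_1\ge\dots\ge\sigma_d$ be the singular values of $X$, and use a basis of left singular vectors. The map $(u,\gamma)\mapsto(-u,-\gamma)$ preserves both the law of $(u,\gamma)$ and the value of $\theta$. So we may restrict $u$ to a hemisphere and write $u=(\cos\phi,\,w\sin\phi)$, with $0\le\phi\le\pi/2$ and $w$ a unit vector in $\R^{d-1}$. The density of $u$ is then proportional to $e^{-D/2}$, where
\[
D=\sigma_1^2-\|X^{\top}u\|^2=\sin^2\phi\cdot w^{\top}Bw,\qquad B=\mathrm{diag}(\sigma_1^2-\sigma_j^2)_{j\ge2}.
\]

\emph{Posterior risk.} Fix $w$ and put $b=w^{\top}Bw$. Since $2\phi/\pi\le\sin\phi\le\phi$,
\[
E[e^{D/4}\mid X,w]\le\frac{\int_0^{\pi/2}e^{-b\phi^2/\pi^2}\phi^{d-2}\,d\phi}{(2/\pi)^{d-2}\int_0^{\pi/2}e^{-b\phi^2/2}\phi^{d-2}\,d\phi}\le\Big(\frac\pi2\Big)^{d-2}\Big(\frac{\pi}{\sqrt2}\Big)^{d-1}.
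\]
The last step substitutes $\phi=\sqrt2\psi/\pi$ in the denominator and keeps only $\psi\le\pi/2$. By Jensen's inequality, $E[D\mid X]\le6d$.

Put $\Xi=uu^{\top}X-\theta_0$. As $\theta_0$ has rank at most one,
\[
\|Z-\Xi\|^2=\|X\|^2-\sigma_1^2+D\le\|X-\theta_0\|^2+D=\|Z\|^2+D .
\]
As $\Xi$ has rank at most two, $\|\Xi\|^2\le2\ip{Z}{\Xi}+D\le2\sqrt2\,\|Z\|_{\op}\|\Xi\|+D$. Hence $\|\Xi\|^2\le8\|Z\|_{\op}^2+2D$. By \eqref{rep} and (F4), $R(\Pi)\le8(4d+1)+12d+d$.

\emph{Poincar\'e constant.} Let $\eta=1/(d+\sigma_1^2)$ and $h(\phi)=\sin\phi+\eta\phi$. The map $u\mapsto z=h(\phi)w$ is a diffeomorphism from the hemisphere onto a ball of radius at most $2$. The singular values of its differential are $h'(\phi)\in[\eta,2]$ and, with multiplicity $d-2$, $h(\phi)/\sin\phi\in[1,1+2\eta]$. So its Jacobian lies in $[\eta,2e^2]$. Moreover, $0\le z^{\top}Bz-D\le6\eta\sigma_1^2\le6$.

Thus the density of $z$ is the log-concave function $e^{-z^{\top}Bz/2}$ on the ball, multiplied by a factor whose supremum is at most $2e^5/\eta$ times its infimum. By (F2) and (F3), its Poincar\'e constant is at most $C/\eta$. The inverse map has differential of norm at most $1/\eta$. Hence the law of $u$ satisfies a Poincar\'e inequality for the spherical gradient, with constant $C/\eta^3$.

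Now let $F(u,\gamma)=f(\theta)$, with $\theta$ as in \eqref{rep}. Then $\|\nabla_\gamma F\|\le\|\nabla f(\theta)\|$ and $\|\nabla_uF\|\le(2\sigma_1+\|\gamma\|)\|\nabla f(\theta)\|$. By the Cauchy--Schwarz inequality,
\[
\|\nabla_uE_\gamma F\|^2\le(8\sigma_1^2+2d)\,E_\gamma\|\nabla f(\theta)\|^2 .
\]
Applying the Gaussian Poincar\'e inequality to the first term below, we obtain
\[
\Var F=E\,\Var_\gamma F+\Var_u(E_\gamma F)\le\big\{1+C\eta^{-3}(8\sigma_1^2+2d)\big\}\,E\|\nabla f(\theta)\|^2 .
\]
This is the stated bound.
\end{proof}

\end{document}
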